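# The Statistical Query Complexity of Learning Monotone Functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the statistical query (SQ) complexity of learning a monotone Boolean function of $n$ variables under the uniform distribution, with noiseless labels. For error $\varepsilon$ between $2/\sqrt n$ and a small absolute constant, the complexity is $\exp\{\Theta((\sqrt n/\varepsilon)\log(\varepsilon\sqrt n))\}$. For every fixed $\varepsilon<1/2$ it is $n^{\Theta(\sqrt n)}$. The 1996 algorithm of Bshouty and Tamon is therefore optimal among SQ algorithms, up to the constant in the exponent. Earlier lower bounds at constant error were $2^{\Omega(\sqrt n)}$. The proof constructs a random monotone function whose mean has no nonconstant low-degree component on any Hamming slice. We obtain it by adding rare long terms to a random DNF, in a way that allows each slice to be corrected separately without violating monotonicity.

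## 1 Introduction

Monotone functions are one of the basic classes in learning under the uniform distribution. Bshouty and Tamon (1996) learn them to error $\varepsilon$ in time $n^{O(\sqrt n/\varepsilon)}$ by estimating all Fourier coefficients of degree $O(\sqrt n/\varepsilon)$. Later work has made the learner proper and agnostic in time $2^{\tilde O(\sqrt n/\varepsilon)}$ (Lange, Rubinfeld and Vasilyan, 2022; Lange and Vasilyan, 2023). In the other direction, Blum, Burch and Langford (1998) prove a lower bound of $2^{\Omega(\sqrt n)}$ at constant error. Blais et al. (2015) strengthen it to $2^{\Omega(\sqrt n/\varepsilon)}$ for $\varepsilon\ge n^{-1/6}$ bounded away from $1/2$. These results leave a factor of $\log n$ in the exponent undecided.

We settle this question in the statistical query model of Kearns (1998). In this model the learner sees approximate expectations instead of individual examples. The Bshouty–Tamon algorithm is of this type, as are most methods based on moments or gradients. We show that the logarithm is necessary.

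There are two results. The first gives matching upper and lower bounds for all $\varepsilon$ from $2/\sqrt n$ to a small constant. The second shows that the cost remains $n^{\Theta(\sqrt n)}$ even if the learner only has to beat random guessing by a fixed margin. Both are unconditional and allow adaptive, randomized and improper learners. They do not give a time lower bound for algorithms outside the SQ model.

Our results are related to earlier SQ lower bounds for monotone classes. Feldman, Lee and Servedio (2011) prove superpolynomial bounds for shallow monotone formulas, and Foroughmand-Araabi and Goliaei (2026) do so for monotone DNF. Those papers concern succinctly represented targets and do not determine the exponent for the full class.

The work closest to ours in method is Dachman-Soled et al. (2015). They show that a monotone function can be close to a bounded function with no low-degree Fourier coefficients, and deduce a bound of $n^{\Omega(\sqrt k/\log k)}$ for *agnostic* learning of monotone $k$-juntas. We take from them the idea of using hypercontractivity to cancel a small low-degree part by a bounded correction. Our problem differs in three respects: 1) the labels are noiseless, so the corrected function must itself be Boolean and monotone; 2) the target uses all $n$ variables, so it cannot be hidden among irrelevant ones; and 3) the cancellation must therefore hold on each Hamming slice separately.

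The construction starts from the random DNF of Talagrand (1996). Matching moments and then applying a random symmetry follows the pattern of Diakonikolas, Kane and Stewart (2017), with permutations in place of rotations. The passage from a variance bound to an SQ bound is standard (Blum et al., 1994; Szörényi, 2009). The new ingredient is the monotone correction.

Section 2 defines the model and recalls the harmonic analysis we need. Section 3 constructs the hard distribution, Section 4 derives the complexity bounds, and Section 5 discusses extensions. All proofs are in Appendix A.

## 2 Setting

We identify $x\in\{0,1\}^n$ with a subset of $[n]$ and write $\mu$ for the uniform distribution. A function $f:\{0,1\}^n\to\{0,1\}$ is monotone if $x\subseteq y$ implies $f(x)\le f(y)$. Norms and inner products refer to the uniform probability measure on the domain in question. Logarithms are natural, and $(a)_j=a(a-1)\cdots(a-j+1)$.

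### 2.1 Statistical queries

A statistical query is a function $\phi:\{0,1\}^n\times\{0,1\}\to[-1,1]$. An oracle for $f$ with tolerance $\tau\in(0,1]$ returns any number within $\tau$ of $E_{x\sim\mu}\,\phi(x,f(x))$.

**Definition 1.** An algorithm that makes at most $Q$ queries of tolerance $\tau$ has *cost* $Q/\tau^2$. It *learns to error $\varepsilon$* if, for every monotone $f$ and every oracle for $f$, it outputs with probability at least $2/3$ a Boolean function $\hat f$ with $\mu(\hat f\ne f)\le\varepsilon$. We write $\mathrm{SQ}(n,\varepsilon)$ for the infimum of the costs of such algorithms.

Queries may be adaptive, and neither the computation nor the form of $\hat f$ is restricted.

### 2.2 Functions on a slice

Let $\Omega_\ell=\{x:|x|=\ell\}$. For $j\le n/2$, let $H_j$ be the span of the polynomials $\prod_{i=1}^j(x_{a_i}-x_{b_i})$ with $2j$ distinct indices. We use the following standard facts (Filmus, 2016; Filmus and Mossel, 2019).

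**(H1)** Every function $u$ on $\Omega_\ell$ has a unique representation $u=\sum_{j\le\min(\ell,n-\ell)}u_j$ with $u_j\in H_j$. It agrees on $\Omega_\ell$ with a polynomial of degree at most $t$ if and only if $u_j=0$ for all $j>t$. In that case we say that $u$ has degree at most $t$.

**(H2)** The spaces $H_j$ are mutually orthogonal under every exchangeable distribution $\nu$. For $p\in H_j$ we have $E_\nu p^2=c(p)\,\nu[j]$, where $c(p)$ does not depend on $\nu$. Here $\nu[j]=2^j(\ell)_j(n-\ell)_j/(n)_{2j}$ for the uniform distribution on $\Omega_\ell$, and $\nu[j]=(2\theta(1-\theta))^j$ for the product distribution $\mu_\theta$ with marginal means $\theta$.

**(H3)** The $H_j$ are absolutely irreducible, pairwise non-isomorphic representations of the symmetric group, of dimensions $d_j=\binom nj-\binom n{j-1}$. By Schur orthogonality, for functions $u,\psi$ on $\Omega_\ell$ and a uniform permutation $\pi$ of the coordinates,
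$$E_\pi\langle u\circ\pi,\psi\rangle^2=\sum_j\|u_j\|_2^2\,\|\psi_j\|_2^2/d_j .$$

We also use biased hypercontractivity (O'Donnell, 2014, Theorem 10.21). If $\theta\le1/2$ and $p$ is a polynomial of degree at most $t$, then
$$E_{\mu_\theta}p^4\le(9/\theta)^t\,(E_{\mu_\theta}p^2)^2.\tag{1}$$

For $k\le\ell$, a function $u$ on $\Omega_\ell$ and a function $h$ on $\Omega_k$, define
$$(A_ku)(T)=E[u(x)\mid x\supseteq T],\qquad (Bh)(x)=E[h(T)\mid T\subseteq x],$$
where $x$ is uniform on $\Omega_\ell$ and $T$ is a uniform $k$-subset of $x$. Then $\langle u,Bh\rangle=\langle A_ku,h\rangle$, and $A_k$ preserves means and does not increase the $L^1$ norm. The slice $\ell$ will be clear from context.

## 3 The Hard Distribution

We want a random monotone function that is unpredictable at typical points, while every fixed query returns almost the same value on nearly all realizations. Property (H3) suggests how to obtain one. If a function has no components of degrees $1,\dots,t$ on any slice, a random permutation of its variables makes the variance of every query about $\binom nt^{-1}$ or smaller.

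A random DNF with terms of width $w$ is a natural candidate. Our estimate for its low-degree components, however, is only $e^{-\Omega(w)}$, whereas we need $n^{-\Omega(w)}$. We therefore cancel these components exactly, in expectation, by adding rare terms of a much larger width $k$.

The difficulty is that each slice needs its own correction, while a term that is active on one slice must remain active on all higher slices. We resolve this by letting the activation threshold of each long term increase by a fixed amount from one slice to the next. Any corrections of at most half that amount then preserve monotonicity, however they vary across slices.

**Assumption 1.** We have $n\ge300$, and $m,w,k,t$ are positive integers such that, with $\theta=k/n$,
$$\max(m,w,k)\le n/20,\qquad 2t\le k,\qquad mw\le n/5,\tag{2}$$
$$w\ge 60\,\theta m+20\,t\log(102/\theta)+40\log n.\tag{3}$$

Let $\ell_*=\lfloor n/2\rfloor$. The construction takes place on the window $L=\{\ell:|\ell-\ell_*|\le m\}$, which lies in $[0.4n,0.6n]$. For $\ell\in L$, define
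$$\lambda_\ell=\frac{\binom\ell w}{\binom{\ell_*}w}\log2,\qquad a_\ell=e^{-\lambda_\ell},\qquad \kappa=\frac{(\theta/34)^t}{\sqrt{n+1}},\qquad \alpha=\frac{\kappa}{n^2\binom{\ell_*+m}{k}},\qquad s_\ell=\alpha\binom\ell k .$$

---

**Procedure 1.** *The random monotone function $F$.*

1. Fix a family $\mathcal S$ of $w$-sets as in Lemma A.4. Let $g(x)=1$ if $x$ contains no member of $\mathcal S$, and $g(x)=0$ otherwise.
2. For each $\ell\in L$, use Lemma A.5 to fix $h_\ell:\Omega_k\to[-1,1]$ such that $g\exp(-s_\ell Bh_\ell)$ has no components of degrees $1,\dots,t$ on $\Omega_\ell$.
3. Set $b_\ell(T)=\alpha\{2(\ell-\ell_*+m)+1+h_\ell(T)\}$. Draw independent standard exponential variables $Z_T$, for $T\in\Omega_k$.
4. Let $f=0$ on the slices below $L$ and $f=1$ on the slices above $L$. For $|x|\in L$, let $f(x)=1$ if and only if $g(x)=0$, or $Z_T\le b_{|x|}(T)$ for some $k$-set $T\subseteq x$.
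5. Draw an independent uniform permutation $\pi$, and set $F=f\circ\pi$.

---

**Proposition 3.1.** *Under Assumption 1, Procedure 1 is well defined and every realization of $F$ is monotone. The mean $\bar F(x)=E F(x)$ satisfies*
$$|\bar F(x)-(1-a_{|x|})|\le 2/n\qquad\text{whenever }|x|\in L.\tag{4}$$
*Moreover, for every $\psi:\{0,1\}^n\to[-1,1]$,*
$$\operatorname{Var}\langle F,\psi\rangle\le V:=2^{-k}+n\Big/\binom nt.\tag{5}$$

The numbers $a_\ell$ lie in $[1/4,3/4]$. Hence (4) says that $F(x)$ is uncertain at every point of the window, while (5) says that a single query reveals almost nothing about $F$.

## 4 Query Complexity

The following proposition turns these two properties into a lower bound. Let $\Delta=E_{x\sim\mu}\min\{\bar F(x),1-\bar F(x)\}$.

**Proposition 4.1.** *Under Assumption 1, if $V\le1/(6n^2)$ and $\varepsilon\le\Delta-1/n$, then $\mathrm{SQ}(n,\varepsilon)\ge1/(8V)$.*

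It remains to choose the parameters.

### 4.1 Learning to small error

To force error $\varepsilon$, the window needs only about $\varepsilon\sqrt n$ slices. The constraint $mw\le n/5$ then allows $w$, and with it $t$, to be of order $\sqrt n/\varepsilon$.

**Theorem 4.2.** *There are absolute constants $c,C,\varepsilon_0,n_0>0$ such that, for all $n\ge n_0$ and $2/\sqrt n\le\varepsilon\le\varepsilon_0$,*
$$c\,\frac{\sqrt n}{\varepsilon}\log(\varepsilon\sqrt n)\ \le\ \log\mathrm{SQ}(n,\varepsilon)\ \le\ C\,\frac{\sqrt n}{\varepsilon}\log(\varepsilon\sqrt n).$$
*The upper bound holds for all $2/\sqrt n\le\varepsilon<1/2$.*

The upper bound is that of Bshouty and Tamon (1996), and the lower bound is the new part. For $\varepsilon\ge n^{-1/6}$, its exponent exceeds that of Blais et al. (2015) by a factor of order $\log n$.

### 4.2 Learning with a small advantage

For error close to $1/2$, the window must contain almost all of the mass, and $a_\ell$ must be close to $1/2$ on most of it. This calls for a wider window and shorter terms.

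**Theorem 4.3.** *There is an absolute constant $c>0$ such that, for every $\gamma\in(0,1/2)$ and all $n\ge n_0(\gamma)$,*
$$\log\mathrm{SQ}\big(n,\tfrac12-\gamma\big)\ge\frac{c\,\gamma}{\log(1/\gamma)}\,\sqrt n\,\log n .$$

Combining this with the upper bound in Theorem 4.2 gives the order of the exponent at every fixed accuracy.

**Corollary 4.4.** *For every fixed $\varepsilon\in(0,1/2)$, we have $\mathrm{SQ}(n,\varepsilon)=n^{\Theta(\sqrt n)}$.*

**Remark 1** (Isotonic regression). Suppose that $X$ is uniform on $[0,1]^n$ and that the response is an unknown monotone function of $X$ with values in $[0,1]$, observed without noise. An SQ estimator with squared $L^2$ error at most $\varepsilon$ has cost at least $\mathrm{SQ}(n,4\varepsilon)$. To see this, restrict to Boolean targets that depend only on the bits $\mathbb 1\{X_i>1/2\}$. Averaging a query given these bits turns it into a query on the cube. Averaging the estimate in the same way does not increase its error, and rounding at $1/2$ then gives a classifier with error at most $4\varepsilon$.

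## 5 Conclusion

We have determined the SQ complexity of learning monotone functions up to a constant in the exponent. In particular, the logarithmic factor in the Bshouty–Tamon bound cannot be removed by any SQ algorithm. Two extensions are left open here.

**Vanishing advantage.** Theorem 4.3 fixes $\gamma$ and loses a factor $\log(1/\gamma)$, because a wide window forces us to shorten the correcting terms. We do not know whether this loss is necessary.

**Convex sets.** Learning convex sets under the Gaussian measure has a similar logarithmic gap (Klivans, O'Donnell and Servedio, 2008). Our correction switches a term on at a chosen slice, which preserves monotonicity. The corresponding operation on spherical shells does not preserve convexity, so a different construction is needed.

## Appendix A Lemmas and Proofs

Assumption 1 is in force in Section A.1, except in Lemma A.2, which states its own hypotheses. We put
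$$r=\lfloor n/5\rfloor,\qquad \beta=\sqrt n\,e^{-w/10}.$$

### A.1 Lemmas

**Lemma A.1.** *For every $\ell\in L$:*

(a) $1/4\le a_\ell\le3/4$ *and* $|a_\ell-1/2|\le2w|\ell-\ell_*|/n$;

(b) $16\cdot9^t\beta/\kappa\le s_\ell\le\kappa/n^2$. *In particular,* $s_\ell\le\kappa/24$ *and* $\beta\le1/n$.

*Proof.* For $v\le n/20$ and $\ell\ge0.4n$,
$$1\le\binom{\ell+1}v\Big/\binom\ell v=1+\frac v{\ell+1-v}\le e^{3v/n}.\tag{6}$$
Taking $v=w$ gives
$$|\log(\lambda_\ell/\log2)|\le3w|\ell-\ell_*|/n\le0.6<\log2.$$
Hence $\lambda_\ell\in[\tfrac12\log2,\,2\log2]$, which gives the first claim in (a). The second claim follows because $z\mapsto\exp(-e^z)$ is $e^{-1}$-Lipschitz.

Taking $v=k$ in (6) gives $\kappa n^{-2}e^{-6\theta m}\le s_\ell\le\kappa n^{-2}$. Since $9\cdot34^2=102^2$, the lower bound in (b) holds provided
$$e^{w/10}\ge16\,n^{5/2}(n+1)\,(102/\theta)^{2t}\,e^{6\theta m}.$$
This follows from (3), because $16n^{5/2}(n+1)\le n^4$ for $n\ge300$. The last two claims use $\kappa\le1$. ∎

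**Lemma A.2.** *Let $2t\le k\le\ell$ and $\ell+t\le3N/4$. Let $u$ be a function on the slice of weight $\ell$ in $\{0,1\}^N$, and put $u_{\le t}=\sum_{j\le t}u_j$. Then*
$$\|A_ku\|_2\ge(k/8N)^{t/2}\,\|u_{\le t}\|_2 .$$
*If $u$ has degree at most $t$, then so does $A_ku$.*

*Proof.* Let $p=\prod_{i\le j}(x_{a_i}-x_{b_i})$ with $j\le\min(\ell,N-\ell)$, and let $T$ be a $k$-set. If $T$ contains both or neither of the indices in some pair, then $p(T)=0$. In that case $(A_kp)(T)=0$ as well, by swapping the two indices.

Otherwise $T$ contains exactly one index of each pair. For $x\supseteq T$, the value $p(x)$ then equals $p(T)$ if $x$ avoids the other $j$ indices, and is zero if it does not. Thus, in all cases,
$$(A_kp)(T)=\frac{(N-\ell)_j}{(N-k)_j}\,p(T).$$
By linearity this holds for all $p\in H_j$, which proves the claim about the degree.

By (H2), the functions $A_ku_j$ are mutually orthogonal. For $j\le t$, (H2) also gives
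$$\|A_ku_j\|_2^2=\frac{(k)_j(N-\ell)_j}{(\ell)_j(N-k)_j}\,\|u_j\|_2^2\ge\Big(\frac{(k/2)(N/4)}{N^2}\Big)^j\|u_j\|_2^2 .$$
Summing over $j\le t$ proves the inequality. ∎

**Lemma A.3.** *Let $\ell\in L$, and let $q$ have degree at most $t$ on $\Omega_\ell$. Then:*

(a) $\|A_kq\|_1\ge\kappa\|q\|_2$;

(b) $\|A_k(qu)\|_1\le9^t\,\|q\|_2\,\|A_ru\|_2$ *for every function $u$ on $\Omega_\ell$.*

*Proof.* (a) By Lemma A.2 with $N=n$, the function $p=A_kq$ has degree at most $t$ on $\Omega_k$, and $\|p\|_2\ge(\theta/8)^{t/2}\|q\|_2$. Extend $p$ to the cube by its representation in (H1).

For $j\le t\le k/2$, the ratio of $\mu_\theta[j]$ to the corresponding quantity for $\Omega_k$ is at most
$$\frac{k^j(n-k)^j}{(k)_j(n-k)_j}\le4^j.$$
Hence $E_{\mu_\theta}p^2\le4^t\|p\|_2^2$ by (H2). Since $k$ is a mode of the binomial distribution with parameters $n$ and $\theta$, we have $\mu_\theta(\Omega_k)\ge1/(n+1)$. Therefore (1) gives
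$$\|p\|_4^4\le(n+1)\,E_{\mu_\theta}p^4\le(n+1)(144/\theta)^t\,\|p\|_2^4 .$$
By Hölder's inequality,
$$\|p\|_1\ge\frac{\|p\|_2^3}{\|p\|_4^2}\ge\frac{(\theta/144)^{t/2}}{\sqrt{n+1}}\,\|p\|_2\ge\kappa\|q\|_2,$$
where the last step uses $8\cdot144<34^2$.

(b) Fix $T\in\Omega_k$. The set $\{x\in\Omega_\ell:x\supseteq T\}$ is a slice of weight $\ell-k$ in $N=n-k$ variables, and $q$ has degree at most $t$ on it. So its inner product with $u$ on this slice involves only the components of $u$ of degree at most $t$ there.

We bound these components by Lemma A.2, applied on this slice with $r-k$ in place of $k$. The hypotheses hold because $2t\le n/10\le r-k\le\ell-k$ and $\ell-k+t\le0.6n\le3N/4$. Since $(r-k)/(8N)\ge1/81$, we obtain
$$\big|E[qu\mid x\supseteq T]\big|\le9^t\,\big(E[q^2\mid x\supseteq T]\big)^{1/2}\,\big(E[(A_ru)(R)^2\mid R\supseteq T]\big)^{1/2},$$
where $R$ is uniform on $\Omega_r$. Averaging over $T$ and applying the Cauchy–Schwarz inequality proves (b). ∎

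**Lemma A.4.** *There is a family $\mathcal S$ of $w$-sets such that $g(x)=\mathbb 1\{x\text{ contains no member of }\mathcal S\}$ satisfies, for every $\ell\in L$,*
$$\|A_r(g-a_\ell)\|_2\le\beta,$$
*where $g$ is restricted to $\Omega_\ell$.*

*Proof.* Include each $w$-set in $\mathcal S$ independently with probability $1-\exp\{-(\log2)/\binom{\ell_*}w\}$. For $x,y\in\Omega_\ell$ we then have $Eg(x)=a_\ell$. Put $z=\lambda_\ell\binom{|x\cap y|}w/\binom\ell w$, so that $z\le\lambda_\ell$. Then
$$\operatorname{Cov}(g(x),g(y))=e^{-2\lambda_\ell}(e^z-1)\le ze^{-\lambda_\ell}\le\binom{|x\cap y|}w\Big/\binom\ell w .$$

Let $R$ be uniform on $\Omega_r$. Given $R$, let $x$ and $y$ be independent uniform supersets of $R$ in $\Omega_\ell$. Finally, let $S$ be a uniform $w$-subset of $x$. The covariance bound gives
$$E\|A_r(g-a_\ell)\|_2^2\le P(S\subseteq y).$$
Given $(R,x,S)$, put $J=|S\setminus R|$. The conditional probability that $S\subseteq y$ is $(\ell-r)_J/(n-r)_J\le0.6^J$.

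Given $(x,S)$, the set $R$ is a uniform $r$-subset of $x$. It therefore contains any fixed $D\subseteq S$ with probability at most $(r/\ell)^{|D|}\le2^{-|D|}$. Expanding the product below over such $D$ gives
$$E\,0.6^J=E\prod_{i\in S}\big(0.6+0.4\cdot\mathbb 1\{i\in R\}\big)\le0.8^w\le e^{-w/5}.$$
The expected sum of $\|A_r(g-a_\ell)\|_2^2$ over $\ell\in L$ is thus at most $ne^{-w/5}=\beta^2$. Some realization of $\mathcal S$ attains this bound. ∎

**Lemma A.5.** *Let $g$ be as in Lemma A.4 and let $\ell\in L$. There is $h:\Omega_k\to[-1,1]$ such that $g\exp(-s_\ell Bh)$ has no components of degrees $1,\dots,t$ on $\Omega_\ell$.*

*Proof.* Write $s=s_\ell$ and $a=a_\ell$. Let $\Pi$ be the orthogonal projection onto the components of degrees $1,\dots,t$. By compactness, some $h\in[-1,1]^{\Omega_k}$ minimizes $\|\Pi(ge^{-sBh})\|_2^2$. Put
$$G=ge^{-sBh},\qquad q=\Pi G,$$
and suppose that $q\ne0$.

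For any $h'\in[-1,1]^{\Omega_k}$, the derivative of the objective at $h$ in the direction $h'-h$ is $-2s\langle A_k(qG),h'-h\rangle$. This must be nonnegative. Taking $h'$ to be the sign of $A_k(qG)$, and using $|h|\le1$, we get
$$\langle qG,Bh\rangle=\langle A_k(qG),h\rangle=\|A_k(qG)\|_1 .\tag{7}$$

For $|y|\le1$ we have $0\le1-(1+y)e^{-y}\le y^2$. Applying this with $y=sBh(x)$ shows that $|g-G-sG\,Bh|\le s^2$ pointwise. Since $\langle q,G\rangle=\|q\|_2^2$, equation (7) yields
$$\langle q,g\rangle\ge\|q\|_2^2+s\,\|A_k(qG)\|_1-s^2\|q\|_2 .\tag{8}$$

Next, write $G=a+(g-a)+(G-g)$, and note that $|G-g|\le e^s-1\le2s$. Lemmas A.1, A.3 and A.4 give
$$\|A_k(qG)\|_1\ge\big(\kappa/4-9^t\beta-2s\big)\|q\|_2 .\tag{9}$$
On the other hand, $q$ has mean zero and $A_k$ preserves means. So Lemmas A.3(b) and A.4 give
$$\langle q,g\rangle=\langle q,g-a\rangle\le\|A_k(q(g-a))\|_1\le9^t\beta\,\|q\|_2 .\tag{10}$$

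Combining (8)–(10) and dividing by $\|q\|_2$, we find
$$\|q\|_2\le(1+s)9^t\beta+3s^2-s\kappa/4 .$$
By Lemma A.1(b), each of the first two terms on the right is at most $s\kappa/8$. Hence $\|q\|_2\le0$, a contradiction. ∎

### A.2 Proofs of main results

*Proof of Proposition 3.1.* Lemmas A.4 and A.5 show that the procedure is well defined. Write $i_\ell=\ell-\ell_*+m\in\{0,\dots,2m\}$. Since $|h_\ell|\le1$,
$$2\alpha\,i_\ell\le b_\ell(T)\le2\alpha(i_\ell+1).$$
So $b_\ell(T)$ is nonnegative and nondecreasing in $\ell$. If $x\subseteq y$ both lie in the window and $f(x)=1$, the term that witnesses this also witnesses $f(y)=1$. Together with the values assigned outside the window, this shows that $f$ and $F$ are monotone.

We next compute the mean. For $x\in\Omega_\ell$ with $\ell\in L$, let
$$I(x)=\sum_{T\subseteq x}b_\ell(T)=s_\ell(2i_\ell+1)+s_\ell Bh_\ell(x).$$
By Lemma A.1(b), $0\le I(x)\le(4m+2)/n^2\le1/n$. By independence of the $Z_T$,
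$$Ef(x)=1-g(x)e^{-I(x)}=1-e^{-s_\ell(2i_\ell+1)}\,g(x)\,e^{-s_\ell Bh_\ell(x)} .$$
By the choice of $h_\ell$, the function $Ef$ has no components of degrees $1,\dots,t$ on $\Omega_\ell$. The same holds on slices outside $L$, where $f$ is constant.

The value $\bar F(x)$ is the average of $Ef$ over the slice containing $x$. On $\Omega_\ell$, the average of $ge^{-I}$ is within $1/n$ of the average of $g$. By Lemma A.4, the latter is within $\beta\le1/n$ of $a_\ell$. This proves (4).

For (5), we use the decomposition
$$\operatorname{Var}\langle F,\psi\rangle=E\operatorname{Var}\big(\langle F,\psi\rangle\mid\pi\big)+\operatorname{Var}\langle(Ef)\circ\pi,\psi\rangle .\tag{11}$$
For $x$ and $y$ in the window, put
$$K(x,y)=\sum_{T\subseteq x\cap y}\min\{b_{|x|}(T),b_{|y|}(T)\},$$
so that $K(x,y)\le I(x)$. Then
$$\operatorname{Cov}(f(x),f(y))=g(x)g(y)\,e^{-I(x)-I(y)}\big(e^{K(x,y)}-1\big)\in[0,K(x,y)].$$
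The covariance is zero if either point lies outside the window. A uniform $y\in\{0,1\}^n$ contains a given $k$-set with probability $2^{-k}$. So, for $x$ in the window, the average covariance over $y$ is at most $2^{-k}I(x)\le2^{-k}$. Since $|\psi|\le1$, the first term in (11) is at most $2^{-k}$.

For the second term, let $u=Ef-\bar F$. Then $|u|\le1$, and on every slice $u$ has only components of degree greater than $t$. For $t<j\le n/2$,
$$d_j=\binom nj\frac{n-2j+1}{n-j+1}\ge\frac1n\binom nt .$$
Write $\langle\cdot,\cdot\rangle_\ell$ for the inner product on $\Omega_\ell$. Jensen's inequality and (H3) give
$$E_\pi\langle u\circ\pi,\psi\rangle^2\le\sum_{\ell=0}^n\mu(\Omega_\ell)\,E_\pi\langle u\circ\pi,\psi\rangle_\ell^2\le n\Big/\binom nt .$$
Since $\bar F$ is permutation invariant, the left side is the second term in (11). ∎

*Proof of Proposition 4.1.* For a query $\phi$ and a function $u$ on the cube, define
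$$v_\phi(u)=E_{x\sim\mu}\,\phi(x,0)+\langle u,\phi(\cdot,1)-\phi(\cdot,0)\rangle .$$
The exact answer to $\phi$ for the target $F$ is $v_\phi(F)$. By (5), it has mean $v_\phi(\bar F)$ and variance at most $4V$. Consider the oracle that answers $v_\phi(\bar F)$ whenever this is within $\tau$ of $v_\phi(F)$, and answers exactly otherwise. This is a valid oracle for $F$.

Take an algorithm that learns to error $\varepsilon$ with at most $Q$ queries, and fix its random choices. Run it with the answers $v_\phi(\bar F)$. If it does not produce a hypothesis within $Q$ queries, stop it and assign an arbitrary one. This run determines at most $Q$ queries and a hypothesis $\hat f$, none of which depends on $F$. By Chebyshev's inequality, the actual run differs from this one with probability at most $4QV/\tau^2$.

The error of $\hat f$ is
$$\mu(\hat f\ne F)=E_{x\sim\mu}\hat f(x)+\langle F,1-2\hat f\rangle.$$
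Its mean is at least $\Delta$, and its variance is at most $V$. It is therefore at most $\varepsilon$ with probability at most $n^2V\le1/6$. Averaging over the random choices of the algorithm gives $2/3\le4QV/\tau^2+1/6$, which is the claim. ∎

*Proof of Theorem 4.2.* We begin with the lower bound, taking $n_0$ large throughout. By Stirling's formula, there is an absolute constant $c_1\in(0,1]$ such that $\mu(\Omega_\ell)\ge c_1/\sqrt n$ whenever $|\ell-\ell_*|\le\sqrt n$. Let $\varepsilon_0=c_1/7$, and choose
$$m=\Big\lceil\frac{6\varepsilon\sqrt n}{c_1}\Big\rceil,\qquad w=\Big\lfloor\frac n{5m}\Big\rfloor,\qquad k=\Big\lfloor\frac n{1000}\Big\rfloor,\qquad t=\Big\lfloor\frac w{1000}\Big\rfloor .$$
Then $12\le m\le7\varepsilon\sqrt n/c_1\le\sqrt n$ and $\sqrt n/5-1\le w\le n/60$, so (2) holds. The three terms on the right of (3) are at most $0.06\sqrt n$, $0.24w$ and $40\log n$, respectively. Each is at most $w/3$, so (3) holds.

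By (4) and Lemma A.1(a),
$$\Delta\ge\Big(\frac14-\frac2n\Big)(2m+1)\frac{c_1}{\sqrt n}\ge2\varepsilon\ge\varepsilon+\frac1n .$$
Moreover, $c_2\sqrt n/\varepsilon\le t\le\sqrt n/\varepsilon$ for an absolute constant $c_2>0$. Hence
$$t\log(n/t)\ge c_2\,\frac{\sqrt n}{\varepsilon}\log(\varepsilon\sqrt n)\ge c_2\sqrt n\log2 .$$
Since $\binom nt\ge(n/t)^t$ and $t\log(n/t)\le n$, there is an absolute constant $c_3>0$ such that
$$\log(1/V)\ge c_3\,t\log(n/t)-\log(2n).$$
In particular $V\le1/(6n^2)$, and Proposition 4.1 gives the lower bound.

For the upper bound, we recall the argument of Bshouty and Tamon. Let $\varphi=2f-1$, with Fourier coefficients $\varphi_S$. For monotone $f$, the influence of variable $i$ equals $|\varphi_{\{i\}}|$. Therefore
$$\sum_S|S|\,\varphi_S^2=\sum_i|\varphi_{\{i\}}|\le\sqrt n .$$
With $d=\lceil2\sqrt n/\varepsilon\rceil\le n$, the Fourier weight above degree $d$ is at most $\varepsilon/2$.

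There are $M\le(en/d)^d$ coefficients of degree at most $d$. Estimate each by one query of tolerance $\sqrt{\varepsilon/(2M)}$. The resulting polynomial is within squared $L^2$ distance $\varepsilon$ of $\varphi$, so its sign has error at most $\varepsilon$. The cost is $2M^2/\varepsilon$, and its logarithm is $O((\sqrt n/\varepsilon)\log(\varepsilon\sqrt n))$ because $\varepsilon\sqrt n\ge2$. ∎

*Proof of Theorem 4.3.* Fix $\gamma$ and let $n$ be large. Choose
$$m=\Big\lceil\sqrt{n\log(8/\gamma)}\,\Big\rceil,\qquad w=\Big\lfloor\frac{\gamma\sqrt n}{20}\Big\rfloor,\qquad k=\Big\lfloor\frac{\gamma^2n}{10^4}\Big\rfloor,\qquad t=\Big\lfloor\frac{w}{60\log(102/\theta)}\Big\rfloor .$$
On $(0,1/2)$ we have $\gamma\sqrt{\log(8/\gamma)}<1$. It follows that $mw\le n/5$ and $60\theta m\le0.006\,\gamma\sqrt n\le w/3$. The other two terms in (3) are also at most $w/3$. The remaining conditions in (2) hold because $m$, $w$ and $t$ are of order $\sqrt n$, while $k$ is of order $n$ and $k\le n/20$. So Assumption 1 holds.

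By Hoeffding's inequality, $\mu(|x|\notin L)\le2e^{-2m^2/n}\le\gamma/4$. Also $E_{x\sim\mu}\big||x|-\ell_*\big|\le\sqrt n$. Hence (4) and Lemma A.1(a) give
$$\Delta\ge\frac12-\frac\gamma8-\frac{2w}{\sqrt n}-\frac2n\ge\frac12-\gamma+\frac1n .$$

Finally, $\log(102/\theta)\le\log(2\cdot10^6/\gamma^2)\le23\log(1/\gamma)$. Thus $c_4\gamma\sqrt n/\log(1/\gamma)\le t\le\sqrt n$ for an absolute constant $c_4>0$. Since $k$ is of order $n$, the second term of $V$ dominates the first, and so
$$\log(1/V)\ge\tfrac12\,t\log n-\log(2n).$$
In particular $V\le1/(6n^2)$. Proposition 4.1 with $\varepsilon=1/2-\gamma$ completes the proof. ∎
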